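# Linear response for the hard-sphere gas: Kubo's formula beyond the Lyapunov time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study elastic hard spheres in dimension $d\geqslant2$, started in equilibrium and driven by an external field of strength $\eta$. Van Kampen objected to linear response theory on the ground that, because trajectories are exponentially unstable, its derivation applies only to fields which are exponentially small in the observation time $t$. We prove that the error in Kubo's formula is $O(t^C|\eta|^{1+c})$, at every activity and uniformly in the volume. The formula therefore holds up to times which are a power of $1/|\eta|$. The main step is a stability theorem for the law of the trajectories under general small forces, with constants polynomial in the time and in the number of particles.

## 1 Introduction

Consider spheres of unit mass and diameter on the torus $\mathbb T_L=(\mathbb R/L\mathbb Z)^d$, with $d\geqslant2$ and $L\geqslant4$. They carry charges $e_i\in[-1,1]$, collide elastically, and between collisions obey
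$$\dot x_i=v_i,\qquad \dot v_i=\eta\,e_iE(s,x_i).\tag{1}$$
The field $E$ is $C^2$, and it is bounded by $1$ together with its derivatives of order at most two. The initial configuration has the Gibbs law $\mu$ at temperature one and arbitrary activity $\lambda>0$. We write $\omega^\eta_s$ for the configuration at time $s$ and measure
$$\Phi=L^{-d}\sum_i\varphi(x_i,v_i,e_i),\qquad |\varphi|,\ |\nabla_{x,v}\varphi|\leqslant1+|v|^2.\tag{2}$$
With $J_s=\sum_ie_iE(s,x_i)\cdot v_i$, Kubo's formula [Kub57] predicts that
$$\mathbb E\,\Phi(\omega_t^\eta)\approx\mathbb E_\mu\Phi+\eta\chi(t),\qquad \chi(t):=\int_0^t\mathbb E\big[J_s(\omega_s^0)\,\Phi(\omega_t^0)\big]\,ds.\tag{3}$$

This formula is obtained by expanding the dynamics in $\eta$. Van Kampen [vK71] pointed out that each collision amplifies the effect of the field, so that the expansion of a trajectory is useless after a time of order $\log(1/|\eta|)$. The instability is real: hard-ball systems have non-zero Lyapunov exponents [Sim02]. The usual reply is that averages are more stable than trajectories, see [Dor99]. Chernov, Eyink, Lebowitz and Sinai [CELS93] proved this for one thermostatted particle in a planar periodic Lorentz gas. For a deterministic gas of many colliding particles, the validity of (3) beyond the logarithmic time scale has, to our knowledge, remained open.

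Theorem 2 establishes it on polynomial time scales, uniformly in $L$. No decay of correlations is assumed or used. The proof rests on Theorem 3, which matches most equilibrium trajectories with nearby driven ones in a way that almost preserves $\mu$. The two matched trajectories have the same initial and final positions, but slightly different initial velocities. Because the spheres are convex, this boundary value problem has polynomial stability constants (Lemma 8), even though the initial value problem does not.

**Plan.** Section 2 states and discusses the two theorems. Theorem 3 is proved in Section 3. In Section 4 we deduce Theorem 2 and a form of Ohm's law. Two technical proofs are in the appendix.

**Notation.** The letters $C,c>0$ stand for constants that depend only on $d$ and may change from line to line. Constants hidden in $\lesssim$ may also depend on $\lambda$. Vectors carry the Euclidean norm.

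## 2 Preliminaries and main results

Fix a probability law on $[-1,1]$ for the charges. Under $\mu$, the centres form a Poisson process of intensity $\lambda$ on $\mathbb T_L$, conditioned on all distances exceeding $1$. Given the centres, all velocities and charges are independent, and the velocities are standard Gaussian.

Deleting particles preserves the hard-core condition. Mecke's formula therefore gives, for Borel sets $\Lambda\subset\mathbb T_L$ and $B\subset\Lambda^k$,
$$\mathbb E_\mu\big[\#\{k\text{-tuples of distinct centres in }B\}\ \big|\ \text{configuration outside }\Lambda\big]\leqslant\lambda^k\operatorname{Leb}(B).\tag{4}$$

**Definition 1.** For $y\in\mathbb T_L$ and $R\geqslant1$, the *cell* $\Lambda_{y,R}$ is the cube $y+(-R,R)^d$ if $L\geqslant8R$, and all of $\mathbb T_L$ otherwise. In the *cell dynamics*, only the particles with centre in the cell move. The others are frozen and act as fixed scatterers. A mobile particle is also reflected specularly when its centre reaches a face of the cube.

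There are $n\leqslant CR^d$ mobile particles, which we label at random. The *background* consists of $n$, the charges and the frozen particles. Given the background, the mobile centres, lifted to $\mathbb R^d$, form a point $q$ of
$$Q=\{q\in\mathbb R^{dn}:g_a(q)>0\text{ for all }a\}.$$
Here the $g_a$ are the functions
$$|x_i-x_j-p|-1\quad(i<j,\ p\in L\mathbb Z^d),\qquad |x_i-b|-1,\qquad R\pm(x_i-y)^\alpha\quad(1\leqslant\alpha\leqslant d),$$
where $b$ runs through the lifted frozen centres. The last two types are absent if the cell is the torus.

Each $g_a$ is convex and $\sqrt2$-Lipschitz. On $\{g_a>-1/2\}$ it is smooth, satisfies $|\nabla g_a|\geqslant1$, and has derivatives of orders one to three bounded by $C$. Every collision is a specular reflection of $v\in\mathbb R^{dn}$ at some $\{g_a=0\}$. Between collisions we allow a general force,
$$\dot q=v,\qquad\dot v=\eta F(s,q,v),\tag{5}$$
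which may depend measurably on the background and is periodic if the cell is the torus.

Equation (1) corresponds to $F=(e_iE(s,x_i))_i$. For this force, almost every trajectory is global and has only isolated, transversal reflections, each at a single $\{g_a=0\}$. Moreover, the flow maps are invertible almost everywhere and preserve $dq\,dv$. This is Alexander's theorem [Ale75], and the appendix recalls the argument in the presence of a force. In particular, $\mu$ is invariant under the undriven cell dynamics.

**Theorem 2.** *There are $C,c>0$, depending only on $d$, such that for all $L\geqslant4$, $t\geqslant1$ and $|\eta|\leqslant1$,*
$$\big|\mathbb E\,\Phi(\omega_t^\eta)-\mathbb E_\mu\Phi-\eta\chi(t)\big|\lesssim t^C|\eta|^{1+c}.$$
*In particular, the error is $O(|\eta|^{1+c/2})$ uniformly in $L$ and in $1\leqslant t\leqslant|\eta|^{-c/(2C)}$.*

**Theorem 3.** *Fix a cell $\Lambda_{y,R}$, a time $t\geqslant1$ and $0<|\eta|\leqslant1$. Let $F$ be $C^2$ and bounded by $A$ together with its derivatives of order at most two. Put $\Theta=R+t+A$. Then there is a coupling $(\omega,\omega')$ of $\mu$ with itself such that, outside an event of probability $\lesssim\Theta^C|\eta|^c$:*

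*i. $\omega$ and $\omega'$ have the same background;*

*ii. the undriven cell trajectory $(q,v)$ from $\omega$ and the driven cell trajectory $(q',v')$ from $\omega'$ both exist on $[0,t]$, and*
$$\sup_{s\leqslant t}|q(s)-q'(s)|+|v(0)-v'(0)|+|v(t)-v'(t)|\leqslant|\eta|^c.$$

**Remark 4.** The closest earlier results concern one particle in a planar dispersing billiard [CELS93, Che01, DZ13], or uniformly hyperbolic systems [Rue97]. They reach the steady state, but use uniform hyperbolicity and fast mixing, and they concern a fixed number of degrees of freedom. A hard-sphere gas is only semi-dispersing.

Several of our ingredients are classical.

- The monotone quadratic form in Lemma 8 goes back to Sinai [Sin70, SC87].
- Finite-time shadowing by Newton's method appears in [SY91].
- The determinant identity (11) is of the type of Hill's formula [BT10].
- Splitting a response into a shadowing term and a Jacobian term underlies [Rue97].
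- Section 4 uses Kawasaki's identity [EM90], the entropy method [GPV88] and Sinai's cluster dynamics [Sin74].

The new point is that convexity alone gives polynomial bounds on both the shadowing map and its Jacobian, outside a set of small probability.

**Remark 5.** We do not prove that $\chi(t)$ converges as $t\to\infty$, and we do not treat steady states. Our exponents are far from optimal. Some polynomial restriction on $t$ is to be expected: there is no thermostat in (1), so a gas with finite positive conductivity should heat up appreciably by time $\eta^{-2}$.

## 3 Proof of Theorem 3

Let $M\geqslant M_0\Theta^d$, where $M_0=M_0(d)$ is large. In particular $n,t,A\leqslant M$. Divide $[0,t]$ into $m=\lceil tM^3\rceil$ steps of length $h=t/m\in[M^{-3}/2,M^{-3}]$. Let $\phi_k^\eta$ be the flow map of (5), with reflections, from time $(k-1)h$ to time $kh$.

A state $w=(q,v)$ is called *regular* if

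- (R1) $|v|<M^{1/4}$;
- (R2) at most one index $a$ has $g_a(q)\leqslant M^{-2}$;
- (R3) $|\nabla g_a(q)\cdot v|>M^{-2}$ whenever $g_a(q)\leqslant M^{-2}$;
- (R4) $g_a(q)>M^{-4}$ for all $a$.

Let $\mathcal G$ be the set of initial data whose undriven trajectory is regular at each of the times $0,h,\dots,mh$. Since $\mu$ is invariant, a typical trajectory stays away from multiple and grazing collisions in this sense.

**Lemma 6.** $\mu(\mathcal G^c)\lesssim\Theta^{2d+1}M^{-1/2}$.

**Proof.** By (4), the expected number of indices $a$ with $g_a\leqslant\rho$ is $\lesssim R^d\rho$ for $\rho\leqslant1$. Given the positions, $\nabla g_a\cdot v$ is Gaussian with variance at least one. Hence (R3) and (R4) each fail with probability $\lesssim R^dM^{-4}$.

If (R2) fails, two different constraints are almost active. Each confines a relative position, or one coordinate of a position, to a layer of width $M^{-2}$. They cannot concern the same pair of particles, because $L\geqslant4$. Nor can they concern the same coordinate of one particle, because $R\geqslant1$. The two confined quantities are therefore distinct integration variables in (4), and (R2) fails with probability $\lesssim R^{2d}M^{-4}$.

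Summing over the $m+1$ times gives a contribution $\lesssim tR^{2d}M^{-1}$. Finally, $|v|$ is conserved and $\mu(|v|\geqslant M^{1/4})\lesssim R^dM^{-1/2}$. $\square$

Between regular states, a single step depends smoothly on the data and on the force. The proof is in the appendix.

**Lemma 7.** *Suppose that $w$ and $\phi_k^0(w)$ are regular. The undriven trajectory from $w$ has at most one collision during the step, and none in its first $M^{-5}$ units of time. On $\{|\eta|\leqslant M^{-8},\ |w'-w|\leqslant M^{-8}\}$, the map $(\eta,w')\mapsto\phi^\eta_k(w')$ is defined and $C^2$, with first and second derivatives bounded by $M^C$.*

Composing these bounds would lose a factor $M^{Cm}$. We consider all steps at once instead. For $\mathbf w=(w_0,\dots,w_m)$ with $w_k=(q_k,v_k)$, set
$$\Gamma_\eta(\mathbf w)=\big(q_0,\ q_m,\ w_1-\phi_1^\eta(w_0),\ \dots,\ w_m-\phi_m^\eta(w_{m-1})\big).$$
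The domain and the target have the same dimension $2dn(m+1)$. On both we use the maximum of the Euclidean norms of the blocks.

**Lemma 8.** *If $\mathbf w$ is the undriven orbit of a point of $\mathcal G$, then $\|D\Gamma_0(\mathbf w)^{-1}\|\leqslant M^C$.*

**Proof.** Write $\zeta=(\xi,\pi)$ for a variation of $(q,v)$, and put $\mathcal Q(\zeta)=\xi\cdot\pi$. A free flight of duration $\tau$ sends $\zeta$ to $(\xi+\tau\pi,\pi)$, and so increases $\mathcal Q$ by $\tau|\pi|^2$.

Now consider a reflection at $\{g=0\}$, with normal $\nu=\nabla g/|\nabla g|$ and incoming velocity $v$, so that $v\cdot\nu<0$. Let $\mathcal R=I-2\nu\otimes\nu$. The collision point varies by the tangent vector
$$\xi_*=\xi-\frac{\xi\cdot\nu}{v\cdot\nu}\,v,$$
and the normal varies by $\nu_*=D\nu\,\xi_*$, which is orthogonal to $\nu$. Differentiating the reflection law gives
$$\xi^+=\mathcal R\xi,\qquad \pi^+=\mathcal R\pi-2(v\cdot\nu_*)\nu-2(v\cdot\nu)\nu_*.\tag{6}$$
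Thus $|\xi^+|=|\xi|$, and the convexity of $g$ yields
$$\mathcal Q(\zeta^+)-\mathcal Q(\zeta)=-2(v\cdot\nu)\,\xi_*\cdot\nu_*=\frac{2|v\cdot\nu|}{|\nabla g|}\,\nabla^2g(\xi_*,\xi_*)\geqslant0.$$
Let $A_k=D\phi_k^0(w_{k-1})$ and $(\xi',\pi')=A_k\zeta$. By Lemma 7, the step is either one flight, or two flights separated by a reflection. The first flight lasts at least $M^{-5}$. Consequently
$$\mathcal Q(A_k\zeta)\geqslant\mathcal Q(\zeta)+M^{-5}|\pi|^2,\qquad|\xi'|\leqslant|\xi|+|\pi|+|\pi'|.\tag{7}$$

Take any sequence $\zeta_0,\dots,\zeta_m$, put $u_k=\zeta_k-A_k\zeta_{k-1}$, and define
$$U=\max\{|\xi_0|,|\xi_m|,|u_1|,\dots,|u_m|\},\qquad Z=\max_k|\zeta_k|,\qquad P=\max_{k<m}|\pi_k|.$$
We must show that $Z\leqslant M^CU$. Since $|\mathcal Q(\zeta_k)-\mathcal Q(\zeta_k-u_k)|\leqslant U(Z+U)$, the first inequality in (7) gives
$$M^{-5}|\pi_{k-1}|^2\leqslant\mathcal Q(\zeta_k)-\mathcal Q(\zeta_{k-1})+U(Z+U).$$
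Sum over $k$, and use $|\mathcal Q(\zeta_0)|,|\mathcal Q(\zeta_m)|\leqslant UZ$, to obtain
$$P^2\leqslant M^5(m+2)\,U(Z+U).\tag{8}$$
For $1\leqslant k<m$, the second inequality in (7) gives $|\xi_k|\leqslant|\xi_{k-1}|+2P+2U$. Hence $|\zeta_k|\leqslant3m(P+U)$ for all $k<m$. Lemma 7 also gives $|\zeta_m|\leqslant M^C|\zeta_{m-1}|+U$. As $m\leqslant2M^4$, we conclude that $Z\leqslant M^C(P+U)$. With (8) this implies $Z^2\leqslant M^CU(Z+U)$, and so $Z\leqslant M^CU$. $\square$

**Proof of Theorem 3.** Fix $K=K(d)\geqslant8$ such that $M^K$ bounds the dimension $2dn(m+1)$, the derivatives in Lemma 7 and the norm in Lemma 8. Choose
$$M=|\eta|^{-1/(7K)},\qquad r=M^{-4K},\qquad c=1/(14K).$$
If $M<M_0\Theta^d$, the asserted probability bound is trivial. We may therefore assume that the preceding lemmas apply. Fix the background. By Lemma 7, $\mathcal G$ is open.

*Step 1: the shadowing map.* Let $\mathbf w$ be the undriven orbit of $w_0\in\mathcal G$. Put $\mathsf L=D\Gamma_0(\mathbf w)$, and let $\mathcal B$ be the closed ball of radius $r$ about $\mathbf w$. For $\mathbf u\in\mathcal B$ and $\eta'\in\{0,\eta\}$, Lemmas 7 and 8 give
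$$\|\mathsf L^{-1}D\Gamma_{\eta'}(\mathbf u)-I\|\leqslant M^{2K}(r+|\eta|)\leqslant2M^{-2K}\leqslant\tfrac12.\tag{9}$$
In particular, $\Gamma_0$ and $\Gamma_\eta$ are injective on $\mathcal B$. The same lemmas give
$$\|\mathsf L^{-1}(\Gamma_\eta(\mathbf w)-\Gamma_0(\mathbf w))\|\leqslant M^{2K}|\eta|\leqslant r/8.$$
Thus $\mathbf u\mapsto\mathbf u-\mathsf L^{-1}(\Gamma_\eta(\mathbf u)-\Gamma_0(\mathbf w))$ is a contraction of $\mathcal B$. Its fixed point $\mathbf w'$ satisfies
$$\Gamma_\eta(\mathbf w')=\Gamma_0(\mathbf w)=(q_0,q_m,0,\dots,0),\qquad\|\mathbf w'-\mathbf w\|\leqslant r/4.\tag{10}$$
So $\mathbf w'$ is a true driven orbit with the same initial and final positions as $\mathbf w$. Define $\Sigma(w_0)=w_0'$. The inverse function theorem and uniqueness in $\mathcal B$ show that $\Sigma$ is $C^1$ on $\mathcal G$.

*Step 2: injectivity.* Suppose that $\Sigma(w_0)=\Sigma(\tilde w_0)$. The two driven orbits then coincide. By (10), the undriven orbits satisfy $\|\mathbf w-\tilde{\mathbf w}\|\leqslant r/2$ and $\Gamma_0(\mathbf w)=\Gamma_0(\tilde{\mathbf w})$. Hence $w_0=\tilde w_0$. If the cell is the torus, $\Sigma$ commutes with lattice translations, so it is also injective on the quotient.

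*Step 3: the Jacobian.* Let $\Pi_\eta$ send an initial state to the pair of positions at times $0$ and $t$ under (5). The change of variables
$$\mathbf w\mapsto\big(w_0,\ (w_k-\phi_k^\eta(w_{k-1}))_{k=1}^m\big)$$
is block triangular with identity diagonal. In the new variables, $\Gamma_\eta$ leaves the last $m$ blocks unchanged. It follows that
$$|\det D\Gamma_\eta(\mathbf w')|=|\det D\Pi_\eta(w_0')|,\qquad|\det\mathsf L|=|\det D\Pi_0(w_0)|.\tag{11}$$
Since $\Pi_\eta\circ\Sigma=\Pi_0$, we obtain from (9) and (11) that
$$|\det D\Sigma(w_0)|^{-1}=\big|\det\big(\mathsf L^{-1}D\Gamma_\eta(\mathbf w')\big)\big|\leqslant(1+2M^{-2K})^{M^K}\leqslant1+M^{-1}.$$

*Step 4: the coupling.* Given the background, $\mu$ has density proportional to $1_Q(q)e^{-|v|^2/2}$. The map $\Sigma$ fixes $q$ and changes $|v|^2/2$ by at most $rM^{1/4}\leqslant M^{-1}$. By Steps 2 and 3,
$$\mu(\Sigma(B))\geqslant(1-2/M)\,\mu(B)\qquad\text{for all Borel sets }B\subset\mathcal G.$$
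Both marginals of the measure $(1-2/M)\,(\mathrm{id},\Sigma)_*(\mu|_{\mathcal G})$ are therefore at most $\mu$. Adding the normalized product of the two remainders gives a coupling of $\mu$ with itself. By Lemma 6, it satisfies $\omega\in\mathcal G$ and $\omega'=\Sigma(\omega)$ outside an event of probability
$$\lesssim\Theta^{2d+1}M^{-1/2}=\Theta^{2d+1}|\eta|^c.$$

In that case the two states differ by at most $r$ at each time $kh$. Both speeds stay below $2M^{1/4}$, so the positions always differ by at most $r+4M^{1/4}h$. The sum in ii is thus at most $M^{-1/2}=|\eta|^c$. $\square$

## 4 Linear response uniformly in the volume

From now on $F=(e_iE(s,x_i))_i$. Fix a smooth $\psi\geqslant0$ with integral one and support in the open unit ball, and put
$$\Phi_y=\sum_i\psi(x_i-y)\varphi(x_i,v_i,e_i).$$
Write $\langle\cdot\rangle$ for the average over $y\in\mathbb T_L$, so that $\Phi=\langle\Phi_y\rangle$. Let $\omega_s^{\eta,y}$ be the dynamics in the cell $\Lambda_{y,R}$, started from the same configuration as $\omega^\eta_s$.

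In the cell dynamics, the kinetic energy increases up to time $s$ by $\eta Y^\eta_s$, where
$$Y_s^\eta=\int_0^sF(u,q(u))\cdot v(u)\,du.$$
Since phase volume is preserved, the law $\mu_s^y$ of $\omega_s^{\eta,y}$ satisfies Kawasaki's identity
$$\frac{d\mu_s^y}{d\mu}(\omega_s^{\eta,y})=e^{\eta Y_s^\eta}.\tag{12}$$
Together with Theorem 3, this gives Kubo's formula in a cell. Put $\chi_{y,R}=\mathbb E[\Phi_y(\omega_t^{0,y})Y_t^0]$.

**Lemma 9.** *For $R,t\geqslant1$ and $|\eta|\leqslant1$,*
$$\big|\mathbb E\,\Phi_y(\omega_t^{\eta,y})-\mathbb E_\mu\Phi_y-\eta\chi_{y,R}\big|\lesssim(R+t)^C|\eta|^{1+c}.$$

**Proof.** Write $S=R+t\geqslant2$. We have $|F|\leqslant\sqrt n$, so $|v(s)|\leqslant|v(0)|+t\sqrt n$ on $[0,t]$. Therefore
$$|Y_t^\eta|\leqslant S^C(1+|v(0)|),\qquad|\Phi_y(\omega_t^{\eta,y})|\leqslant S^C(1+|v(0)|^2).\tag{13}$$
These bounds already imply the claim when $|\eta|\geqslant S^{-C'}$, for any fixed $C'$. We choose $C'$ so large that $\mathbb Ee^{2|\eta Y_t^\eta|}\lesssim1$ for all smaller $|\eta|$.

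By (12), $\mathbb E_\mu\Phi_y=\mathbb E[\Phi_y(\omega_t^{\eta,y})e^{-\eta Y_t^\eta}]$. The inequality $|1-e^{-x}-x|\leqslant x^2e^{|x|}$ then gives
$$\mathbb E\,\Phi_y(\omega_t^{\eta,y})-\mathbb E_\mu\Phi_y=\eta\,\mathbb E\big[\Phi_y(\omega_t^{\eta,y})Y_t^\eta\big]+O(S^C\eta^2).$$

It remains to compare the expectation on the right with its value at $\eta=0$. Use the coupling of Theorem 3, with $A\leqslant S^C$. On its good event, the two work integrals differ by
$$\int_0^t\big(F(s,q)-F(s,q')\big)\cdot v'\,ds+\int_0^tF(s,q)\cdot d(q-q').$$
After an integration by parts in the second term, this is bounded in absolute value by $S^C(1+|v(0)|)\sup_s|q-q'|$. By (2), the two values of $\Phi_y$ differ by at most $S^C(1+|v(0)|^2)|\eta|^c$. The good event thus contributes $\lesssim S^C|\eta|^c$. By (13) and the Cauchy–Schwarz inequality, its complement contributes $\lesssim S^C|\eta|^{c/2}$. $\square$

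Next we replace the torus by cells. The error has to be smaller than the response, which is of order $\eta$. This is possible because the relative entropy per unit volume is of order $\eta^2$.

Choose $\varepsilon=\varepsilon(d,\lambda)\in(0,1]$ with $\lambda\operatorname{Leb}\{1<|x|\leqslant1+\varepsilon\}\leqslant1/2$, and put $R_0=(80t/\varepsilon)^2$.

**Lemma 10.** *For $t\geqslant1$, $R\geqslant R_0$ and $|\eta|\leqslant1$,*
$$\big\langle\mathbb E\,|\Phi_y(\omega_t^\eta)-\Phi_y(\omega_t^{\eta,y})|\big\rangle\lesssim R^C\big(\eta^2+2^{-R^{1/4}}\big).$$

**Proof.** We may assume that $L\geqslant8R$, since otherwise the two dynamics coincide.

*Step 1: entropy.* Let $\bar n\leqslant CR^d$ be the largest possible number of mobile particles. Write $H(s)$ for the relative entropy $H(\mu_s^y|\mu)$. By (12),
$$H(s)=\eta\int_0^s\mathbb E_{\mu^y_u}[F\cdot v]\,du,$$
and this is bounded on $[0,t]$. The velocities are Gaussian under $\mu$, so $\log\mathbb E_\mu e^{\alpha F\cdot v}\leqslant\alpha^2\bar n/2$ for all real $\alpha$. The entropy inequality
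$$\mathbb E_{\mu'}f\leqslant H(\mu'|\mu)+\log\mathbb E_\mu e^f\tag{14}$$
then gives $|\mathbb E_{\mu^y_u}[F\cdot v]|\leqslant\sqrt{2\bar nH(u)}$. Hence $\sup_{s\leqslant t}H(s)\leqslant2\bar n\eta^2t^2$. The same argument applies to the law $\mu_s$ of $\omega_s^\eta$. For $s\leqslant t$ we have obtained
$$H(\mu_s^y|\mu)\leqslant CR^d\eta^2t^2,\qquad H(\mu_s|\mu)\leqslant CL^d\eta^2t^2.\tag{15}$$

*Step 2: fast particles and long chains.* Put $V=R^{1/4}$ and $k=\lceil R^{1/4}\rceil$. A *chain* is a sequence of distinct particles whose consecutive distances are at most $1+\varepsilon$. Define
$$B_y=1\{\Lambda_{y,R}\text{ contains a chain of }k\text{ particles}\}+\frac18\sum_{x_i\in\Lambda_{y,R}}|v_i|^21\{|v_i|>V\}.$$
By (4), the conditional probability of such a chain, given the outside of the cell, is at most $\lambda(2R)^d2^{1-k}$. For a standard Gaussian velocity, $\mathbb E[e^{|v_i|^2/8};|v_i|>V]\leqslant Ce^{-V^2/8}$. Therefore
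$$\log\mathbb E_\mu\big[e^{B_y}\,\big|\,\text{outside of }\Lambda_{y,R}\big]\lesssim R^d2^{-R^{1/4}}.\tag{16}$$

The torus contains $\lfloor L/(2R)\rfloor^d$ disjoint cells. Apply (14) to $\mu_s$ and the sum of the corresponding $B_y$, and bound the exponential moment by using (16) on one cell after another. Then average over all translates of this family of cells. For $\mu_s^y$, apply (14) to $B_y$ alone. Together with (15), this gives
$$\big\langle\mathbb EB_y(\omega_s^\eta)+\mathbb EB_y(\omega_s^{\eta,y})\big\rangle\lesssim\beta:=R^d\big(\eta^2t^2+2^{-R^{1/4}}\big),\qquad s\leqslant t.\tag{17}$$

Divide $[0,t]$ into $\ell=\lceil4tV/\varepsilon\rceil$ equal intervals. Call a trajectory *calm* in $\Lambda=\Lambda_{y,R}$ if $\Lambda$ contains no chain of $k$ particles at the start of any interval, and
$$\int_0^t\sum_{x_i\in\Lambda}|v_i|\,1\{|v_i|>V\}\,ds<\varepsilon/4.$$
Let $\mathcal C_y$ be the event that both $\omega^\eta$ and $\omega^{\eta,y}$ are calm. By (17) and Markov's inequality,
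$$\langle\mathbb P(\mathcal C_y^c)\rangle\lesssim(\ell+t)\beta.\tag{18}$$
Along a calm trajectory, each particle travels less than $\varepsilon/2$ inside $\Lambda$ during each interval.

*Step 3: finite speed of propagation.* We work on $\mathcal C_y$ and write $\Lambda(\varrho)=y+(-\varrho,\varrho)^d$. Suppose that, at the start of an interval, the two configurations agree in $\Lambda(\varrho)$, where $4k<\varrho\leqslant R$. Let $I$ be the set of particles joined by a chain in $\Lambda(\varrho)$ to a particle in $\Lambda(\varrho-3k)$. This set is the same in both systems.

Chains have fewer than $k$ particles, so $I$ lies in $\Lambda(\varrho-k-4)$. In either system, every particle outside $I$ is at distance more than $1+\varepsilon$ from $I$. No such particle meets $I$ during the interval. Indeed, if it remains in $\Lambda$, then both it and the particles of $I$ move by less than $\varepsilon/2$. If it does not remain in $\Lambda$, it stays within $\varepsilon/2$ of the complement of $\Lambda$. The particles of $I$ do not reach the walls either.

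Hence $I$ evolves as an isolated system, identically in the two dynamics. Every particle which ends the interval in $\Lambda(\varrho-4k)$ belongs to $I$. So the configurations agree in that smaller cube at the end of the interval.

The choice of $R_0$ ensures that $4k\ell\leqslant40tR^{1/2}/\varepsilon\leqslant R/2$. By induction, the configurations agree in $\Lambda(R/2)$ at time $t$. Thus $\Phi_y(\omega_t^\eta)=\Phi_y(\omega_t^{\eta,y})$ on $\mathcal C_y$.

Finally, at most $C$ particles contribute to $\Phi_y$, so $|\Phi_y|\leqslant C(V^2+B_y)$. By (17) and (18), the quantity in the lemma is $\lesssim V^2(\ell+t)\beta$. Since $t\leqslant R$, the claim follows. $\square$

**Proof of Theorem 2.** Put
$$\Delta(\eta)=\mathbb E\,\Phi(\omega_t^\eta)-\mathbb E_\mu\Phi,\qquad\chi_R=\langle\chi_{y,R}\rangle.$$
By Lemmas 9 and 10, there are $C_1\geqslant1$ and $c_1\in(0,1]$, depending only on $d$, such that
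$$|\Delta(\eta)-\eta\chi_R|\lesssim R^{C_1}\big(|\eta|^{1+c_1}+2^{-R^{1/4}}\big)\qquad\text{for all }R\geqslant R_0,\ |\eta|\leqslant1.\tag{19}$$

The number $\chi_R$ does not depend on $\eta$. We may therefore apply (19) at both $R$ and $2R$ with the auxiliary value $\eta=R^{-(C_1+1)/c_1}$. Subtracting and dividing by this value gives $|\chi_R-\chi_{2R}|\lesssim R^{-1}$. Once $8R>L$, the cell is the torus and $\chi_R=\chi(t)$. Summation over dyadic scales yields
$$|\chi_R-\chi(t)|\lesssim R^{-1},\qquad R\geqslant R_0.\tag{20}$$

Now let $0<|\eta|\leqslant1$ be given, and take $R=R_0|\eta|^{-a}$ with $a=c_1/(2C_1)$. Then $R^{C_1}2^{-R^{1/4}}\lesssim R^{-2/a}\leqslant\eta^2$. From (19) and (20),
$$|\Delta(\eta)-\eta\chi(t)|\lesssim t^{2C_1}|\eta|^{1+c_1/2}+\eta^2+|\eta|^{1+a}\lesssim t^{2C_1}|\eta|^{1+a}.\qquad\square$$

For a constant field we obtain Ohm's law, with the time-dependent conductivity given by the Einstein relation.

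**Corollary 11.** *Let the charges be $\pm1$ with equal probability, and let $E\equiv u$ be a constant unit vector. Denote by*
$$j_\eta(t)=L^{-d}\,\mathbb E\sum_ie_i\,u\cdot v^\eta_i(t)$$
*the current density. For the undriven gas, with trajectories lifted to $\mathbb R^d$, put*
$$\sigma(t)=\frac1{2L^d}\frac d{dt}\,\mathbb E\sum_i\big(u\cdot(x_i(t)-x_i(0))\big)^2.$$
*There is $c=c(d)>0$ such that $|j_\eta(t)-\sigma(t)\eta|\lesssim|\eta|^{1+c}$ for all $L\geqslant4$ and $1\leqslant t\leqslant|\eta|^{-c}$.*

**Proof.** Apply Theorem 2 with $\varphi=e\,u\cdot v$, for which $\mathbb E_\mu\Phi=0$. The charges are centred and independent of each other and of the undriven motion. Hence only diagonal terms contribute to (3), and
$$\chi(t)=L^{-d}\int_0^t\mathbb E\sum_i(u\cdot v_i(s))(u\cdot v_i(t))\,ds=\sigma(t).\qquad\square$$

## 5 Appendix

**Proof of Lemma 7.** Measure time from the start of the step, and write $w=(q,v)$. Let $|\eta|\leqslant M^{-8}$ and $|w'-w|\leqslant M^{-8}$. Reflections preserve the speed and $|\eta F|\leqslant M^{-7}$. So the trajectory from $w'$ has speed less than $2M^{1/4}$ and stays within $3M^{-11/4}$ of $q$.

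It can therefore meet $\{g_a=0\}$ only if $g_a(q)\leqslant M^{-2}$, and by (R2) there is at most one such index. The flow of (5) without obstacles is $C^2$ in $\eta$, the initial state, and the initial and final times. In the range under consideration its derivatives are bounded by $M^C$. This proves the lemma if there is no such index.

Otherwise, let $f(s)$, $0\leqslant s\leqslant h$, be the value of $g_a$ along the solution from $w'$ that ignores the obstacles. We have $|f''|\leqslant CM^{1/2}$, and hence
$$|f'(s)-\nabla g_a(q)\cdot v|\leqslant CM^{-5/2}.$$
By (R3), $f'$ has constant sign and $|f'|\geqslant M^{-2}/2$. If $f_0$ is the corresponding function for $\eta=0$ and $w'=w$, then $|f-f_0|\leqslant CM^{-8}$.

Suppose first that the undriven trajectory from $w$ does not collide. Then $f_0$ is monotone, and by (R4) it exceeds $M^{-4}$ at both ends. So $f>0$, and the perturbed trajectory does not collide either.

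Suppose next that the undriven trajectory collides at time $\tau$. By (R1) and (R4) at both ends of the step,
$$\min\{\tau,h-\tau\}\geqslant\tfrac12M^{-17/4}.$$
Thus $f$ has a unique zero $\tau'$. It satisfies $|\tau'-\tau|\leqslant CM^{-6}$ and lies in $(0,h)$. By the implicit function theorem, $\tau'$ is $C^2$ in $(\eta,w')$, with derivatives bounded by $M^C$.

Just after the reflection, the time derivative of $g_a$ is at least $M^{-2}/2$. The bound on the second derivative keeps it positive for the rest of the step, so there is no second collision. Hence $\phi_k^\eta$ is composed of the smooth flow up to $\tau'$, one reflection, and the smooth flow from $\tau'$ to $h$. The chain rule gives the stated bounds. $\square$

**Existence of the dynamics.** Let $F=(e_iE(s,x_i))_i$. Fix the cell, $\eta$, $t\geqslant1$ and a bound on the initial speed. The speed on $[0,t]$ then has a bound independent of $M$.

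For large $M$, the estimate on $f''$ above shows that a state satisfying (R1)–(R3) can be evolved for time $h$ with at most one reflection, which is transversal. After discarding the null set where this reflection occurs at an endpoint, the step map is injective, by backward uniqueness. It also preserves volume. Indeed, the vector field between collisions is divergence-free, and at a reflection the force only adds a term linear in $\xi$ to $\pi^+$ in (6).

The fixed-time estimates in the proof of Lemma 6 do not involve the dynamics. They show that the states of bounded speed violating (R2) or (R3) have measure $O(M^{-4})$ with respect to $e^{|v|^2/2}\mu$. For each background, this measure is a multiple of $dq\,dv$. There are $O(M^3)$ steps, so the construction fails on a set of measure $O(M^{-1})$. Letting $M\to\infty$ gives existence almost everywhere. The same argument backwards in time gives invertibility. $\square$
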